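\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sI}{\mathsf I}
\newcommand{\sfs}{\mathsf s}
\newcommand{\su}{\mathsf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\sgn}{sgn}
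\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Enhanced area law for one-dimensional metals]{A non-zero Drude weight enforces an enhanced area law\\ of the entanglement entropy, with or without interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional lattice systems with a conserved charge, an arbitrary interaction of finite range and stationary disorder. We prove that in every ergodic ground state with finite compressibility and non-zero Drude weight, the entanglement entropy of $L$ consecutive sites is at least $(\frac13-o(1))\ln L$. The coefficient is optimal. The proof uses no exact solution, no small parameter and no assumption of a conformal scaling limit. Together with known results on two-point functions, it yields a logarithmically enhanced area law for weakly interacting fermion chains without a known exact solution.
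\end{abstract}

\maketitle

\section{Introduction}

The entanglement entropy $S(L)$ of a block of $L$ sites is a basic characteristic of the ground state of a quantum chain. It stays bounded if the chain has a spectral gap \cite{Has07} or, more generally, if correlations decay exponentially \cite{BH15}. This is the area law. At a quantum critical point, conformal field theory predicts instead the growth $\frac13\ln L$ times the central charge \cite{HLW94,VLRK03,CC04}. A one-dimensional metal is expected to be a Luttinger liquid \cite{Hal81}, whose central charge is at least one, whatever the microscopic interaction.

The general theorems just quoted are upper bounds. In the other direction, Matsui \cite{Mat13} showed that the entropy is unbounded for certain symmetric pure states, but without a rate. The logarithmic laws that we know from the literature rest on explicit structure. (i)~Some frustration-free chains have a ground state in closed form \cite{BCMNS12}. (ii)~For quasi-free fermions the entropy is a functional of the Fermi projection, and its asymptotics is known for free, periodic and locally perturbed Hamiltonians \cite{JK04,LSS14,PS18,MS20}. (iii)~M\"uller, Pastur and Schulte \cite{MPS20} proved a logarithmic lower bound for the random dimer model at its critical energies, although the spectrum is pure point. By contrast, quasi-free fermions obey an area law if the Fermi energy lies in a region of localisation \cite{EPS17,PS26}.

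The title of \cite{MPS20} asks how much delocalisation is needed for the enhancement. An interacting system has no one-particle spectrum, so the question has to be put in terms of transport. Since Kohn \cite{Koh64}, the usual criterion for a metal at zero temperature is a non-zero Drude weight. Does this alone force a logarithmic growth, and does it force the coefficient of conformal field theory?

We show that it does both, provided the compressibility is finite (Theorem~\ref{thm:main}). The two hypotheses concern only the linear response of the charge. The interaction may be arbitrarily strong and may be random. The main step is a rigidity result (Theorem~\ref{thm:rigid}): causality and finite compressibility make the density Gaussian at large scales, and they place both chiral halves of this Gaussian field inside the observable algebras of half-lines. The Drude weight guarantees that the field does not vanish. Strong subadditivity then converts its entanglement into a lower bound for $S(\lambda L)-S(L)$.

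Several ideas come from elsewhere. Scaling limits built from families of local operators go back to Buchholz and Verch \cite{BV95}. Martingale characterisations of Gaussian free fields appear in \cite{BPR20,AP22}, and subsequential limits of a spectral measure are central to the recent solution of the scaling problem for the six-vertex model \cite{DKLM26}. Section~\ref{sec:drude} combines the twist of Lieb, Schultz and Mattis \cite{LSM61} with a corrector in the style of Kipnis and Varadhan \cite{KV86}. Entropy increments were studied through strong subadditivity by Casini and Huerta \cite{CH04}. The modes of Appendix~\ref{app:modes} are those of the Unruh effect \cite{Unr76}; see \cite{VW05} for the extraction of entanglement from a vacuum.

\section{Model and results}

Every site $x\in\Z$ carries a copy of $\C^d$ and a copy $q_x$ of a fixed Hermitian matrix, the charge. We write $\tau_x$ for the translations of the quasi-local algebra. An observable is \emph{neutral} if it is invariant under the gauge group generated by $\sum_xq_x$. The disorder is a standard probability space $(\Xi,\mathbb P)$, possibly a single point, with an invertible measure-preserving map $\vartheta$. For a random observable $b$ we set $b_x(\xi):=\tau_x(b(\vartheta^x\xi))$.

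Let $h$ be a bounded random observable that is self-adjoint, neutral and supported in a fixed finite interval. The formal Hamiltonian $\sum_xh_x$ generates a dynamics $\alpha_t$, which obeys the Lieb--Robinson bound \cite{LR72,NS06}. That is, there are constants $c,C$ such that for $b$ supported in a finite set $X$, the observable $\alpha_t(b)$ lies within $C|X|\,\|b\|e^{c|t|-r}$ of an observable supported within distance $r$ of $X$, uniformly in $\xi$. Lattice fermions are included through the Jordan--Wigner transformation.

A \emph{stationary ground state} is a measurable family $\omega_\xi$ of ground states of $\sum_xh_x(\xi)$ with $\omega_\xi\circ\tau_x=\omega_{\vartheta^x\xi}$. Its mean entanglement entropy is
\[
S(L):=\mathbb E\big[-\operatorname{tr}\varrho_{\xi,L}\ln\varrho_{\xi,L}\big],
\]
where $\varrho_{\xi,L}$ is the density matrix of $\omega_\xi$ on $\{1,\dots,L\}$. Let $\cH$ be the direct integral of the GNS spaces, $\Omega$ its cyclic vector and $\la b\ra:=\la\Omega,b\,\Omega\ra$. On $\cH$ there are commuting operators $H\ge0$ and $P$, with $-\pi<P\le\pi$, such that $\alpha_t(b_x)\Omega=e^{itH-ixP}b\,\Omega$. The state is \emph{ergodic} if $\ker P=\C\Omega$.

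Put $\tilde q_x:=q_x-\omega_\xi(q_x)$. The dynamic structure factor $\sfs(dk,d\eps)$ is the joint spectral measure of $(P,H)$ in the vector $\tilde q_0\Omega$. We say that the \emph{compressibility is finite} if there are $k_0>0$ and $\chi<\infty$ with
\begin{equation}\label{eq:comp}
\int_{I\times[0,\infty)}\eps^{-1}\,\sfs(dk,d\eps)\le\chi|I|\qquad\text{for all intervals }I\subset[-k_0,k_0],
\end{equation}
where $1/0:=\infty$. This means that the static density response is bounded at long wavelengths.

With $Q_{>x}:=\sum_{y>x}q_y$, the current through the bond $(0,1)$ is the local observable $j:=i\sum_y[h_y,Q_{>0}]$. We set
\begin{equation}\label{eq:drude}
z(t):=-i\sum_yy\,[q_y,\alpha_t(j)],\qquad \cJ(t):=\la z(t)\ra,\qquad D:=\lim_{T\to\infty}\frac1T\int_0^T\cJ(t)\,dt .
\end{equation}
Thus $\cJ(t)$ is the linear response of the current at time $t$ to a uniform electric pulse at time $0$. Its persistent part $D$ is the \emph{Drude weight}. The limit exists and is non-negative by Lemma~\ref{lem:drude}.

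\begin{theorem}\label{thm:main}
Consider a stationary ground state with finite compressibility and $D>0$. If it is ergodic, then
\begin{equation}\label{eq:main}
\liminf_{L\to\infty}\frac{S(L)}{\ln L}\ge\frac13 .
\end{equation}
In general, the left-hand side is at least $p/3$. Here $p>0$ is the weight of the ergodic components with non-zero Drude weight, defined in \eqref{eq:p}.
\end{theorem}

The Drude weight can be replaced by a static quantity.

\begin{corollary}\label{cor:var}
Consider an ergodic stationary ground state with finite compressibility. If the charge variance $\la(\tilde q_1+\dots+\tilde q_L)^2\ra$ is not $o(\ln L)$, then \eqref{eq:main} holds.
\end{corollary}

For a concrete application, let $|\mu|<1$, let $w$ be even and finitely supported, and consider spinless fermions with occupation numbers $n_x$ and Hamiltonian
\begin{equation}\label{eq:model}
-\frac12\sum_x(a_x^*a_{x+1}+a_{x+1}^*a_x)-\mu\sum_xn_x+g\sum_{x,y}w(x-y)\big(n_x-\tfrac12\big)\big(n_y-\tfrac12\big).
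\end{equation}
Let $\omega^g$ be a limit point of its Gibbs states on rings, in the limit of infinite volume and zero temperature studied in \cite{BM10}.

\begin{corollary}\label{cor:weak}
For all sufficiently small $|g|$, the state $\omega^g$ satisfies $\liminf_{L\to\infty}S(L)/\ln L\ge p_g/3>0$. Here $p_g\to1$ as $g\to0$, and $p_g=1$ if $\omega^g$ is ergodic. In any case, \eqref{eq:model} has a translation-invariant ground state that satisfies \eqref{eq:main}.
\end{corollary}

The proof of Theorem~\ref{thm:main} rests on an intermediate result about a scaling limit, which we now define. Fix integers $L_n\to\infty$ along which $S(L_n)/\ln L_n$ tends to its lower limit, and fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For a bounded function $G$ of the length scale $\ell\ge1$ we put
\[
\Lim G:=\lim_{n\to\mathcal U}\frac1{N_n}\sum_{i=1}^{N_n}G(2^{i/n!}),\qquad N_n:=\lfloor n!\log_2(L_n/\ln L_n)\rfloor .
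\]
This mean vanishes if $G(\ell)\to0$, and it is invariant under $\ell\mapsto s\ell$ for $s\in2^{\mathbb Q}$.

Let $\cH_\infty$ be the Hilbert space obtained from bounded families $(\psi_\ell)$ in $\cH$ with the inner product $\Lim\la\psi_\ell,\psi'_\ell\ra$. It contains $\cH$ as the constant families, and bounded families of operators act on it. For an interval $I\subset\R$, let $\cM_\ell(I)$ be the von Neumann algebra on $\cH$ generated by $L^\infty(\Xi)$ and the observables in $\ell I\cap\Z$. Let $\cM^c(I)$ be the set of bounded families $(B_\ell)$ with $B_\ell\in\cM_\ell(I)'$.

Test functions $f\in C_c^\infty(\R)$ are real unless stated otherwise, and $\hat f(k):=\int f(x)e^{-ikx}dx$. We write $\fH$ for their completion in the norm $\|f\|_{1/2}^2:=\frac1{2\pi}\int|k||\hat f(k)|^2dk$. We define
\[
\rho_\ell(f):=\sum_xf(x/\ell)\tilde q_x,\qquad U(f):=\big(e^{i\rho_\ell(f)}\big)_\ell ,
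\]
and denote by $\Pi$ the projection of $\cH_\infty$ onto the closed span $\cK$ of the vectors $U(f)\Omega$.

Finally, let $\cF$ be the bosonic Fock space over $L^2(\R,|k|dk/2\pi)$, with field operators $\phi(\zeta):=a(\zeta)+a^*(\zeta)$. For open $I$, let $\cR(I)$ be the von Neumann algebra generated by the operators $e^{i\phi(1_{\pm k>0}\hat f)}$ with $f\in C_c^\infty(I)$. It is the local algebra of one right-moving and one left-moving free current.

\begin{theorem}\label{thm:rigid}
Consider a stationary ground state with finite compressibility.
\begin{enumerate}
\item[(i)] The space $\cK$ is the $L^2$-space of a linear random process $(\rho(f))_{f\in\fH}$, with $\Omega=1$ and $U(f)=e^{i\rho(f)}$. There is a random variable $\sK\ge0$, conditionally on which $\rho(f)$ is centred Gaussian with variance $\sK\|f\|_{1/2}^2$. Hence
\[
\cK=\C1_{\sK=0}\oplus(\mathcal L\otimes\cF),\qquad\rho(f)=0\oplus\big(\sqrt\sK\otimes\phi(\hat f)\big),
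\]
where $\mathcal L$ is the $L^2$-space of the law of $\sK$ on $(0,\infty)$.
\item[(ii)] For every open half-line $I$ and every $B\in\cM^c(I)$, the operator $\Pi B\Pi$ commutes with $0\oplus(1\otimes\cR(I))$.
\end{enumerate}
\end{theorem}

\begin{remarks}
(a) The coefficient $1/3$ is attained by \eqref{eq:model} with $g=0$ \cite{JK04}. No matching upper bound follows from our hypotheses, since one may add a decoupled critical chain without charge. We do not prove an upper bound for \eqref{eq:model} either.

(b) Neither hypothesis can be dropped. A band insulator has finite compressibility and $D=0$. For the Heisenberg ferromagnet with charge $S^3$, the product state polarised along the first axis has $D>0$ and infinite compressibility. Both obey the area law.

(c) For quasi-free fermions the charge variance bounds the entropy from below \cite{Kli06}, and this is the starting point of \cite{MPS20}. A relation between the two quantities for interacting chains was proposed in \cite{SRL10}. Corollary~\ref{cor:var} establishes one in which the coefficient of the entropy does not depend on that of the variance.

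(d) Disordered chains with sufficiently attractive interactions are expected to be metallic \cite{GS88}. Theorem~\ref{thm:main} covers that setting, but we do not verify its hypotheses there.
\end{remarks}

\section{Proof of Theorem~\ref{thm:rigid}}

\subsection{General idea and strategy}

Finite compressibility prevents density waves from standing still, and the Lieb--Robinson bound limits their speed. Right-moving and left-moving waves can therefore be separated by polynomials in the velocity. On a half-line, such polynomials can be realised by local observables. This gives an orthogonality relation which says that the density is predicted linearly from its values on a half-line. A martingale argument yields (i), and a non-commutative version of it yields (ii).

We treat right half-lines; left half-lines follow by reflecting the chain. Inner products are antilinear in the first argument, and $C$ denotes constants that may change from line to line.

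\subsection{The velocities of density waves}

For finitely supported real $F$ put $Q(F):=\sum_xF(x)\tilde q_x$ and $\nabla F(x):=F(x+1)-F(x)$. In a commutator with the neutral observable $h_y$ we may replace $F$ by $F-F(y)$. Hence, for every stationary ground state,
\begin{equation}\label{eq:fsum}
\begin{gathered}
i[H,Q(F)]=\sum_x\nabla F(x)j_x,\\
\|H^{1/2}Q(F)\Omega\|^2=\tfrac12\la[Q(F),[H,Q(F)]]\ra\le C\|\nabla F\|_2^2 .
\end{gathered}
\end{equation}
The bound extends to complex $F$ by the triangle inequality. It says that $\int_\eps\eps\,\sfs(dk,d\eps)\le Ck^2dk$.

Call a function $\Phi(k,\eps)$ \emph{admissible} if it is continuous and $(1+k^2)\Phi$ is bounded. For such $\Phi$ we define $\eta[\Phi]:=(\ell\,\Phi(\ell P,\ell H)\tilde q_0\Omega)_\ell$. For $f\in C_c^\infty(\R)$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\big(\alpha_{\ell t}(\rho_\ell(f))\Omega\big)_\ell=\eta[e^{i\eps t}\hat f(k)]\quad\text{in }\cH_\infty .
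\end{equation}

\begin{lemma}\label{lem:cone}
There is a finite measure $\nu$ on $[-c,c]\setminus\{0\}$ such that $\eta$ extends to an isometry $L^2(\Sigma)\to\cH_\infty$, where
\begin{equation}\label{eq:Sigma}
\int\Phi\,d\Sigma=\int\nu(dv)\int_{vk>0}\Phi(k,vk)\,|k|\,dk .
\end{equation}
In particular, $\eta(f):=\eta[\hat f]$ is defined for $f\in\fH$, and $\|\eta(f)\|\le C\|f\|_{1/2}$.
\end{lemma}

\begin{proof}
Let $\Sigma_\ell$ be the image of $\ell^2\sfs$ under $(k,\eps)\mapsto(\ell k,\ell\eps)$. Then
\[
\int_\eps\eps\,\Sigma_\ell(dk,d\eps)\le Ck^2dk,\qquad\int_\eps\eps^{-1}\Sigma_\ell(dk,d\eps)\le\chi\,dk,
\]
the latter on $|k|\le k_0\ell$. Since $2\le\eps/|k|+|k|/\eps$, the $k$-marginal of $\Sigma_\ell$ is at most $C|k|dk$ on that set. The total mass is at most $C\ell^2$, so $\Sigma_\ell(\{|k|\le r\})\le Cr^2$ for all $r$ and $\ell$.

Define $\Sigma:=\Lim\Sigma_\ell$ on compactly supported continuous functions. The bounds above control the tails in $k$ and $\eps$ uniformly. Thus the family $\eta[\Phi]$ is bounded for admissible $\Phi$, and $\|\eta[\Phi]\|^2=\int|\Phi|^2d\Sigma$. The measure $\Sigma$ inherits these bounds, so it charges neither $\{k=0\}$ nor $\{\eps=0\}$. It is homogeneous of degree two under dilations by $2^{\mathbb Q}$, hence under all dilations. In the coordinates $k$ and $v=\eps/k$ it therefore has the form \eqref{eq:Sigma}, with a finite measure $\nu$ on $\R\setminus\{0\}$.

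By \eqref{eq:poisson} and \eqref{eq:Sigma},
\[
\Lim\big\la[\rho_\ell(f),\alpha_{\ell}(\rho_\ell(g))]\big\ra=-2\pi i\int\sgn(v)\,\nu(dv)\int f(x)g'(x+v)\,dx .
\]
The Lieb--Robinson bound makes this zero if the supports of $f$ and $g$ are more than $c$ apart. So the distributional derivative of the finite signed measure $\sgn(v)\nu(dv)$ vanishes outside $[-c,c]$. Hence $\nu$ vanishes there too.
\end{proof}

\subsection{Linear prediction from a half-line}

Let $f^\sharp$ be the Hilbert transform of $f$, given by the multiplier $-i\sgn k$. It is an isometry of $\fH$. For $\psi\in\cH_\infty$ and a bounded operator $B$ we put
\[
\Lambda(\psi,B):=\la\psi,B\Omega\ra+\la B^*\Omega,\psi\ra .
\]

\begin{lemma}\label{lem:chiral}
If $f\in C_c^\infty(a,\infty)$ and $B\in\cM^c(a,\infty)$, then $\Lambda(\eta(f^\sharp),B)=0$.
\end{lemma}

\begin{proof}
The functions $\Phi\in L^2(\Sigma)$ with $\la\eta[\Phi],B\Omega\ra=\la B^*\Omega,\eta[\Phi]\ra$ form a closed real subspace $\mathcal E$. Let $F(x,t)$ be real, smooth and compactly supported in the wedge $x>a+c|t|$. The self-adjoint operator $\int\alpha_{\ell t}(\rho_\ell(F(\cdot,t)))\,dt$ is exponentially close in norm to $\cM_\ell(a,\infty)$, so its commutator with $B_\ell$ tends to zero. By \eqref{eq:poisson}, $\iint F(x,t)e^{-ikx+i\eps t}dx\,dt$ belongs to $\mathcal E$.

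Take for $F$ the product of $g\in C_c^\infty(a,\infty)$ and the $m$-th derivative of an approximate identity in $t$. Since $\eps=vk$ and $|v|\le c$ on the support of $\Sigma$, we obtain in the limit $v^m\widehat{g^{(m)}}\in\mathcal E$.

The functions $g^{(m)}$ are exactly the test functions on $(a,\infty)$ whose moments of order less than $m$ vanish. They approximate any $f\in C_c^\infty(a,\infty)$ in $\fH$. Indeed, choose $\beta_0,\dots,\beta_{m-1}\in C_c^\infty(1,2)$ with $\int x^{i'}\beta_i=\delta_{ii'}$ for $i,i'<m$, and subtract from $f$ the function
\[
\sum_{i<m}r^{-i-1}\beta_i\big((\cdot-a)/r\big)\int(x-a)^if(x)\,dx .
\]
Its norm is $O(1/r)$, because $\|\cdot\|_{1/2}$ is invariant under dilations and translations.

Hence $v^m\hat f\in\mathcal E$ for every $m\ge0$. Polynomials are dense in $L^2(\nu)$, so $\sgn(v)\hat f\in\mathcal E$. Finally, $\sgn v=\sgn k$ almost everywhere with respect to $\Sigma$, and $\sgn(k)\hat f=i\widehat{f^\sharp}$.
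\end{proof}

The unitaries $U(f)$ represent the additive group $C_c^\infty(\R)$, and $\|U(f)\Omega-\Omega\|\le\|\eta(f)\|\le C\|f\|_{1/2}$. By the spectral theorem, $\cK$ is the $L^2$-space of a linear process $\rho$ with $\Omega=1$ and $U(f)=e^{i\rho(f)}$. Fatou's lemma gives $\|\rho(f)\|_{L^2}\le C\|f\|_{1/2}$, so the process extends to $\fH$. Its law is invariant under $f\mapsto f(\cdot/2)$, by the invariance of $\Lim$. It is also invariant under $f\mapsto f(\cdot-y)$, because rounding $\ell y$ to an integer changes $\rho_\ell(f(\cdot-y))\Omega$ by $o(1)$.

Let $\fH_{<x}$ and $\fH_{>x}$ be the closures of the test functions on the two half-lines at $x$. Let $\cG_{<x}$ and $\cG_{>x}$ be the $\sigma$-algebras generated by the corresponding variables $\rho(f)$. We define a unitary map $\sI:L^2(\R;\R)\to\fH$ by the multiplier $(-ik)^{-1/2}$ and set $W(u):=\rho(\sI u)$. Then
\begin{equation}\label{eq:WH}
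\sI\,L^2(-\infty,x)=\fH_{<x},\qquad\sI\,L^2(x,\infty)=\{f^\sharp:f\in\fH_{>x}\}.
\end{equation}
To see this, note that $\sI$ is the convolution with $(\pi|y|)^{-1/2}1_{y<0}$ and that $\sI^{-1}=-\partial_y\sI$. Both preserve support in a left half-line. For a test function $u$, cutting off $\sI u$ smoothly at distance $r$ costs $O(r^{-1/2})$ in $\fH$. This proves the first identity. The second follows from $\sI u=-(\sI'u)^\sharp$, where $\sI'$ is the mirror image of $\sI$.

\begin{lemma}\label{lem:predict}
Let $B\in\cM^c(a,\infty)$ and $b:=\Pi B\Pi$. Then $b$ commutes with $L^\infty(\cG_{>a})$. For $x\ge a$, $u\in L^2(x,\infty)$ and $Y_1,Y_2\in L^\infty(\cG_{<x})$ we have
\begin{equation}\label{eq:predict}
\la W(u)Y_1,bY_2\ra+\la Y_1,b\,W(u)Y_2\ra=0 .
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because $U(g)$ commutes with $B$ and $\Pi$ when $\supp g\subset(a,\infty)$.

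For the second, we first show that Lemma~\ref{lem:chiral} remains true with $\rho(f^\sharp)$ in place of $\eta(f^\sharp)$. This needs an argument, since $\rho_\ell(g)^2$ is not known to be uniformly integrable. Fix $\varphi\in C_c^\infty(\R)$ with $0\le\varphi\le1$ and $\varphi(0)=1$, and put $\varphi_M(g):=(\varphi(\rho_\ell(g)/M))_\ell$. By Fourier inversion, this operator acts on $\cK$ as multiplication by $\varphi(\rho(g)/M)$, and
\begin{equation}\label{eq:cut}
\varphi_M(g)\eta(g)=\varphi(\rho(g)/M)\rho(g).
\end{equation}

Let $\supp f\subset(a',\infty)$ with $a'>a$. Split an arbitrary test function $g$ as $g_1+g_2$, with supports in $(-\infty,a')$ and $(a,\infty)$, respectively. Then $B_M:=\varphi_M(g_1)B\varphi_M(g_1)$ belongs to $\cM^c(a',\infty)$. Lemma~\ref{lem:chiral} gives
\[
|\Lambda(\eta(g),B_M)|\le C\|B\|\,\|g-f^\sharp\|_{1/2}.
\]
By \eqref{eq:cut}, $\Lambda(\eta(g_1),B_M)\to\Lambda(\rho(g_1),B)$ as $M\to\infty$. The operator $\varphi_{M'}(g_2)$ commutes with $B_M$. Inserting it in front of $\Omega$, using \eqref{eq:cut} and letting $M'\to\infty$, we find $\Lambda(\eta(g_2),B_M)=\Lambda(\rho(g_2),B_M)$, which tends to $\Lambda(\rho(g_2),B)$. Letting $g\to f^\sharp$ yields $\Lambda(\rho(f^\sharp),B)=0$.

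Now apply this on $(x,\infty)$ to $U(f_1)^*BU(f_2)$, where $f_i\in C_c^\infty(-\infty,x)$. By \eqref{eq:WH} we obtain \eqref{eq:predict} for $Y_i=e^{i\rho(f_i)}$. These functions span a weak-$*$ dense subspace of $L^\infty(\cG_{<x})$, and \eqref{eq:predict} is weak-$*$ continuous in each $Y_i$.
\end{proof}

\subsection{The free field}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
(i) Take $B=1$ in \eqref{eq:predict}. By \eqref{eq:WH}, the variables $W(1_{[n,n+1)})$ are stationary, square-integrable martingale differences. We apply the martingale invariance principle \cite[Thm.~18.3]{Bil99} in each ergodic component. It shows that $x\mapsto n^{-1/2}W(1_{[0,\lfloor nx\rfloor)})$ converges in law to a Brownian motion multiplied by an independent factor $\sqrt\sK$.

For $n=2^i$ and dyadic $x$, the law of this process does not depend on large $i$, by dilation invariance. Together with stationarity, this shows that $W$ has the law of $\sqrt\sK$ times an independent white noise. For a test function $g$, the averages of $\rho(g(\cdot\pm i))^2$ over $1\le i\le n$ converge to $\sK\|g\|_{1/2}^2$. So $\sK$ is measurable with respect to every $\cG_{<x}$ and every $\cG_{>x}$. The tensor decomposition is the Wiener--It\^o isomorphism.

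(ii) Let $I=(a,\infty)$ and $b=\Pi B\Pi$. By Lemma~\ref{lem:predict}, $b$ commutes with bounded functions of $\sK$, so we may restrict to $\{\sK>0\}$. From now on, $W$ denotes the standard white noise $W/\sqrt\sK$. Identity \eqref{eq:predict} remains true: absorb $\sK^{-1/2}1_{\sK>\delta}$ into $Y_2$ and let $\delta\to0$. Moreover, $b$ commutes with $W(\gamma)$ whenever $\sI\gamma\in\fH_{>a}$. We claim that
\begin{equation}\label{eq:ito}
\la e^{-iW(u)}Y_1,b\,e^{iW(u)}Y_2\ra=e^{-2\|u\|^2}\la Y_1,bY_2\ra
\end{equation}
for $u\in L^2(a,\infty)$ and $Y_1,Y_2\in L^\infty(\cG_{<a})$.

It suffices to treat dyadic step functions $u$ with compact support in $(a,\infty)$. With $u_x:=u1_{(-\infty,x)}$ we put
\[
\psi_1(x):=Y_1e^{-iW(u_x)+\|u_x\|^2},\qquad\psi_2(x):=Y_2e^{iW(u_x)+\|u_x\|^2}.
\]
These functions are uniformly bounded and are continuous in $x$ with values in $L^4$. We must show that $\la\psi_1(x),b\psi_2(x)\ra$ takes the same value on both sides of $\supp u$.

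Take a dyadic grid $(x_n)$ of small mesh $\delta$. Let $\Delta_n:=W(u1_{[x_n,x_{n+1})})$, with variance $\sigma_n=O(\delta)$. In the step from $x_n$ to $x_{n+1}$, Taylor expansion produces a first-order term, which vanishes by \eqref{eq:predict}. Up to $O(\delta^{3/2})$, the increment is therefore
\begin{equation}\label{eq:incr}
-\la\Delta_n\psi_1,b\Delta_n\psi_2\ra-\tfrac12\la\Delta_n^2\psi_1,b\psi_2\ra-\tfrac12\la\psi_1,b\Delta_n^2\psi_2\ra+2\sigma_n\la\psi_1,b\psi_2\ra,
\end{equation}
with $\psi_i=\psi_i(x_n)$.

Approximate $\sI1_{[0,1)}$ in $\fH$ by a test function, and rescale it to the interval $[x_n,x_{n+1})$. For small $\delta$, the rescaled function is supported in $(a,\infty)$ whenever $\Delta_n\neq0$. Thus $\Delta_n$ is the sum of a Gaussian variable that commutes with $b$ and a Gaussian variable of variance $o(\delta)$, uniformly in $n$. We may therefore move $\Delta_n$ through $b$, and \eqref{eq:incr} equals
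\[
-2\la(\Delta_n^2-\sigma_n)\psi_1(x_n),b\psi_2(x_n)\ra+o(\delta).
\]
To sum over $n$, group the grid points into blocks of fixed length $\delta'$ and freeze $\psi_1,\psi_2$ on each block. The total error vanishes as $\delta'\to0$, uniformly in $\delta$, because $\|\Delta_n^2-\sigma_n\|_{L^4}=O(\delta)$. On each block, $\sum_n(\Delta_n^2-\sigma_n)\to0$ in $L^2$ as $\delta\to0$. This proves \eqref{eq:ito}.

Next fix bounded functions $y_1,y_2$ of $\sK$. For $u_1,u_2\in L^2(\R;\R)$ define
\[
G(u_1,u_2):=e^{\|u_1+u_2\|^2/2}\,\la e^{-iW(u_1)}y_1,b\,e^{iW(u_2)}y_2\ra .
\]
We show that
\begin{equation}\label{eq:Ginv}
G(u_1+u,u_2+u)=G(u_1,u_2)\qquad\text{for }u\in L^2(a,\infty).
\end{equation}
If $u_1-u_2$ is supported in $(-\infty,a)$, this follows from \eqref{eq:ito}. Also, $G(u_1+\gamma,u_2-\gamma)=G(u_1,u_2)$ whenever $\sI\gamma\in\fH_{>a}$. So \eqref{eq:Ginv} holds if $\sI(u_1-u_2)\in\fH_{<a}+\fH_{>a}$. This sum is dense in $\fH$. Indeed, if $f$ is orthogonal to it, then $e^{ika}|k|\hat f$ is a polynomial, which forces $f=0$. Continuity gives \eqref{eq:Ginv} in general.

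The constant function $s\mapsto G(u_1+su,u_2+su)$ extends to an entire function in the obvious way. Evaluating it at $s=-i/2$ gives
\[
\la Ve^{-iW(u_1)}y_1,b\,Ve^{iW(u_2)}y_2\ra=\la e^{-iW(u_1)}y_1,b\,e^{iW(u_2)}y_2\ra,
\]
where $(V\psi)(W):=e^{W(u)/2-\|u\|^2/4}\psi(W-u)$ is the unitary Cameron--Martin shift. The vectors on the right are total, so $b$ commutes with $V$.

Let $f\in C_c^\infty(a,\infty)$. By \eqref{eq:WH} we may take $\sI u=f^\sharp$, and then $V=1\otimes e^{-i\phi(\sgn(k)\hat f)/2}$. Together with the operators $1\otimes e^{i\phi(\hat f)}$, these generate $1\otimes\cR(a,\infty)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The field does not vanish}\label{sec:drude}

Fix a test function $f$ with $\int f'^2=1$ and write $f_\ell(x):=f(x/\ell)$. Let $m_\ell(d\eps)$ be $2\ell\eps$ times the spectral measure of $H$ in the vector $\rho_\ell(f)\Omega$. The next lemma shows that the Drude weight is carried by energies of order at most $1/\ell$.

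\begin{lemma}\label{lem:drude}
For every stationary ground state, $m_\ell$ converges weakly to a finite measure $\sigma$ on $[0,\infty)$ with $\cJ(t)=\int\cos(\eps t)\,\sigma(d\eps)$. In particular, $D=\sigma(\{0\})$. Moreover, for $M\ge1$,
\begin{equation}\label{eq:low}
\liminf_{\ell\to\infty}m_\ell([0,M/\ell])\ge D-C/M .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Gamma_t(x):=-i\la[Q_{>x},\alpha_t(j)]\ra$. Neutrality and the Lieb--Robinson bound give $|\Gamma_t(x)|\le Ce^{c|t|-|x|}$ and $\sum_x\Gamma_t(x)=\cJ(t)$. For real, finitely supported $F$ and $F'$,
\[
2\operatorname{Re}\la Q(F)\Omega,He^{itH}Q(F')\Omega\ra=\la[Q(F),[H,\alpha_t(Q(F'))]]\ra=\sum_{x,y}\nabla F(x)\Gamma_t(x-y)\nabla F'(y).
\]
By \eqref{eq:fsum}, this is at most $C\|\nabla F\|_2\|\nabla F'\|_2$ in modulus. Gradients are dense in $\ell^2(\Z)$, so the Fourier series satisfies $\|\hat\Gamma_t\|_\infty\le C$, uniformly in $t$.

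The terms with $|x|>c|t|$ contribute at most $C$ to $\hat\Gamma_t$ and at most $C(1+|t|)$ to its derivative. The remaining terms form a bounded trigonometric polynomial of degree at most $c|t|$. Bernstein's inequality gives $\|\hat\Gamma_t'\|_\infty\le C(1+|t|)$. With $F=F'=f_\ell$ we obtain
\begin{equation}\label{eq:bern}
\Big|\int\cos(\eps t)\,m_\ell(d\eps)-\cJ(t)\Big|\le C\,\frac{1+|t|}\ell .
\end{equation}
As $\cJ$ is continuous, L\'evy's theorem gives the first claim.

Choose an even $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and $\theta(0)=1$. By Fourier inversion and \eqref{eq:bern}, the integrals of $\theta(\eps\ell/M)$ against $m_\ell$ and against $\sigma$ differ by at most $C/\ell+C/M$. The second integral is at least $D$.
\end{proof}

For a quasi-local random observable $b$, the spatial average $\bar b:=\lim_n\frac1n\sum_{x=1}^nb_x$ exists strongly, by the mean ergodic theorem. It commutes with all observables and with the translations. For $T>0$ we put
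\[
z^T:=\frac1{T^2}\int_0^T\!\!\int_0^T\alpha_t(z(t'-t))\,dt\,dt',\qquad\kappa_T(\eps):=\frac1T\int_0^Te^{i\eps t}dt .
\]
Then $D_T:=\la z^T\ra=\int|\kappa_T|^2d\sigma$ lies in $[D,\cJ(0)]$ and tends to $D$ as $T\to\infty$.

Let $E\neq0$ be a projection in the abelian von Neumann algebra generated by the spatial averages. Ground states form a face of the state space, so $\la E\,\cdot\,\ra/\la E\ra$ is again a stationary ground state, with a reweighted measure $\mathbb P$. By Lemma~\ref{lem:drude}, $\la Ez^T\ra$ lies between $0$ and $\la Ez(0)\ra$ and converges as $T\to\infty$. Hence $\overline{z^T}$ converges weakly to an operator $\hat D$ with $0\le\hat D\le\overline{z(0)}$ and $\la\hat D\ra=D$. We define
\begin{equation}\label{eq:p}
p:=\la1_{\hat D>0}\ra .
\end{equation}
If $D>0$, then $p>0$. If the state is also ergodic, then $\hat D=D$ and $p=1$.

\begin{lemma}\label{lem:Kpos}
If the compressibility is finite, then $\Prob(\sK>0)\ge p$.
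\end{lemma}

\begin{proof}
Fix $T$ and $s>0$. The error terms below may depend on both. Call a random observable $b$ \emph{localised} if it is neutral and can be approximated on $[-r,r]$ with an error exponentially small in $r$, uniformly in $\xi$. This class is stable under $\alpha_t$ and under $b\mapsto\sum_yy[q_y,b]$. For localised $b$,
\begin{equation}\label{eq:grad}
[\rho_\ell(f),b_x]=\sum_y\big(f_\ell(y)-f_\ell(x)\big)[q_y,b_x]=\frac{f'(x/\ell)}\ell\sum_y(y-x)[q_y,b_x]+O(\ell^{-2}).
\end{equation}
Moreover, $\ell$ times this commutator is localised around $x$, with uniform constants.

We set
\[
A:=\frac1T\int_0^T\alpha_t(\rho_\ell(f))\,dt,\qquad Y:=i\ell[H,A],\qquad Z:=-i[A,Y].
\]
By \eqref{eq:fsum}, $Y$ is a sum of $O(\ell)$ localised terms with bounded coefficients. So \eqref{eq:grad} gives $Z=\ell^{-1}\sum_xf'(x/\ell)^2z_x^T+O(\ell^{-1})$ and $[A,Z]=O(\ell^{-1})$ in norm. Consequently,
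\begin{equation}\label{eq:twist}
e^{-isA}\ell He^{isA}=\ell H+sY+\tfrac12s^2Z+O(\ell^{-1}),
\end{equation}
and likewise with $-s$ in place of $s$. The mean ergodic theorem gives $Z\Omega\to\overline{z^T}\Omega$.

Similarly, $X:=A-\rho_\ell(f)$ equals $\sum_x\nabla f_\ell(x)b_x$ with the localised observable $b=\frac1T\int_0^T\int_0^t\alpha_r(j)\,dr\,dt$. Thus $X\Omega\to0$, because $\int f'=0$, and $[X,\rho_\ell(f)]=O(\ell^{-1})$. Duhamel's formula yields
\begin{equation}\label{eq:undress}
\big\|e^{-isA}\Omega-e^{-is\rho_\ell(f)}\Omega\big\|\to0 .
\end{equation}

Since $H\Omega=0$, the matrix element of the left-hand side of \eqref{eq:twist} between $e^{-isA}\Omega$ and $\Omega$ vanishes. With $Y\Omega=i\ell HA\Omega$, this gives
\begin{equation}\label{eq:balance}
\tfrac s2\,\big|\la e^{-isA}\Omega,Z\Omega\ra\big|\le\big|\la e^{-isA}\Omega,\ell HA\Omega\ra\big|+o(1).
\end{equation}
We split $A\Omega=\kappa_T(H)\rho_\ell(f)\Omega$ at the energy $M/\ell$. The low-energy part contributes at most $C\sqrt M$ to the right-hand side, with $C$ independent of $s$. For the high-energy part we use the Cauchy--Schwarz inequality together with
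\begin{align*}
\|(\ell H)^{1/2}e^{-isA}\Omega\|^2&=\tfrac12s^2D_T+o(1),\\
\|(\ell H)^{1/2}1_{\ell H>M}A\Omega\|^2&=\tfrac12\int_{\eps>M/\ell}|\kappa_T|^2dm_\ell\le\tfrac12\big(D_T-D+C/M\big)+o(1).
\end{align*}
The first line follows from \eqref{eq:twist} and $\la Y\ra=0$, the second from Lemma~\ref{lem:drude}. Taking $\Lim$ in \eqref{eq:balance} and using \eqref{eq:undress}, we find
\[
\big|\la U(-sf)\Omega,\overline{z^T}\Omega\ra\big|\le C\sqrt M/s+\sqrt{D_T(D_T-D+C/M)} .
\]

Let $\Pi_0$ be the projection onto the vectors of $\cH_\infty$ that are fixed by $U(sf)$ for all $s$. By Theorem~\ref{thm:rigid}(i) and the Riemann--Lebesgue lemma, $U(-sf)\Omega$ converges weakly to $1_{\sK=0}=\Pi_0\Omega$ as $s\to\infty$. Letting $s$, then $M$, then $T$ tend to infinity, we get $\la\Pi_0\Omega,\hat D\Omega\ra=0$. The operator $\hat D\ge0$ commutes with $\Pi_0$, so $\Pi_0\Omega=\Pi_01_{\hat D=0}\Omega$. Therefore $\Prob(\sK=0)=\|\Pi_0\Omega\|^2\le1-p$.
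\end{proof}

\subsection{The logarithmic lower bound}

We write $S(X|Y)$ for the conditional entropy and $I(X:Y|Z)$ for the conditional mutual information. We use strong subadditivity \cite{LR73} and three of its standard consequences: the concavity of $S(X|Y)$ in the state, its subadditivity over pairs of systems, and the weak monotonicity $S(X|Y)+S(X|Z)\ge0$.

We also use Uhlmann's theorem in the following form \cite{Bur69,Uhl76,Alb83}. For a von Neumann algebra $\mathcal N$ and vectors $\psi,\psi'$,
\begin{equation}\label{eq:uhl}
\inf_{\su\in\mathcal N\text{ unitary}}\|\su\psi-\psi'\|^2\le\sup_{B\in\mathcal N',\,\|B\|\le1}\big|\la\psi,B\psi\ra-\la\psi',B\psi'\ra\big| .
\end{equation}
If $\mathcal N$ is generated by an increasing sequence of von Neumann subalgebras, the infimum can be restricted to their union, by the theorems of Kaplansky and Russo--Dye.

The last ingredient concerns the free field alone and is proved in Appendix~\ref{app:modes}. It involves two auxiliary systems $a$ and $b$, each with Hilbert space $\C^N$ and a reference vector $|0\ra$. We write $M_a$ and $M_b$ for their matrix algebras.

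\begin{lemma}\label{lem:modes}
Let $\epsilon>0$. For every sufficiently large $\lambda$ there are $N$ and unitaries $\su_a\in\cR(-\lambda,-1)\otimes M_a$ and $\su_b\in\cR(1,\lambda)\otimes M_b$ with the following property. If $\su_b\su_a$ is applied to the Fock vacuum tensored with $|0\ra|0\ra$, the resulting state of $ab$ satisfies $-S(a|b)\ge(\frac16-\epsilon)\ln\lambda$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By strong subadditivity and stationarity, $S(L)$ is concave. Being non-negative, it is non-decreasing. We may assume that $S(L+1)-S(L)\to0$, since otherwise it grows linearly.

Fix $\epsilon<1/6$ and a large $\lambda=2^m$. Let the unitaries of Lemma~\ref{lem:modes} act on $\cK\otimes\C^N\otimes\C^N$ through the factor $\cF$, and as the identity on $\{\sK=0\}$. We put
\[
\Psi_0:=\Omega\otimes|0\ra|0\ra,\qquad\Psi_1:=\su_a\Psi_0,\qquad\Psi_2:=\su_b\Psi_1 .
\]
The state of $ab$ in $\Psi_2$ is a mixture of the state from Lemma~\ref{lem:modes}, with weight $\Prob(\sK>0)$, and of $|0\ra|0\ra$. Hence Lemma~\ref{lem:Kpos} gives
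\begin{equation}\label{eq:target}
-S(a|b)_{\Psi_2}\ge p\big(\tfrac16-\epsilon\big)\ln\lambda-\ln2 .
\end{equation}

By Theorem~\ref{thm:rigid}(ii), the vectors $\Psi_0$ and $\Psi_1$ have the same expectations on $\cM^c(-\infty,0)\otimes M_b$. Likewise, $\Psi_1$ and $\Psi_2$ have the same expectations on $\cM^c(1,\infty)\otimes M_a$ and on $\cM^c(-\infty,\lambda)\otimes M_a$.

Given $\delta>0$, approximate $\Psi_1$ and $\Psi_2$ to within $\delta$ by bounded families of vectors, and apply \eqref{eq:uhl} for each $\ell$ to each of these three pairs. Nearly optimal operators $B$ on the right-hand side form a bounded family of the kind just considered. So $\Lim$ of the right-hand side is $O(\delta)$. We obtain an integer $n=n(\ell)$ and three $\xi$-dependent unitaries, which we describe using the intervals
\[
X_1:=[-n,0),\qquad X_2:=[0,\ell],\qquad X_3:=(\ell,\lambda\ell),\qquad X_4:=[\lambda\ell,n].
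\]
The unitary $\su_1$ acts on $X_1a$, the unitary $\su_2$ on $X_3X_4b$, and the unitary $\su_3$ on $X_1X_2X_3b$. As families in $\ell$, both $\su_2\su_1\Psi_0$ and $\su_3\su_1\Psi_0$ lie within $O(\sqrt\delta)$ of $\Psi_2$. We may enlarge $n$ freely.

Now fix $\ell$ and $\xi$. Weak monotonicity and data processing give
\begin{align*}
S(X_3|X_2)+S(X_3|X_4)&\ge S(X_3|X_4)-S(X_3|X_1X_4)=I(X_1:X_3|X_4)\\
&\ge I(a:X_3|X_4)=S(a|X_4)-S(a|X_3X_4),
\end{align*}
where the second line refers to the state after $\su_1$. Since $\su_2$ acts only on $X_3X_4b$, we have $S(a|X_3X_4)\le S(a|b)_{\su_2\su_1}$. Since $\su_3$ acts on neither $a$ nor $X_4$, weak monotonicity gives $S(a|X_4)\ge-S(a|b)_{\su_3\su_1}$.

Take the expectation over $\xi$. The term $\mathbb E\,S(X_3|X_4)$ tends to zero as $n\to\infty$, because $S(L+1)-S(L)\to0$. We conclude that
\begin{equation}\label{eq:increment}
S(\lceil\lambda\ell\rceil)-S(\lceil\ell\rceil)\ge-\mathbb E\,S(a|b)_{\su_2\su_1}-\mathbb E\,S(a|b)_{\su_3\su_1}.
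\end{equation}

We average \eqref{eq:increment} over $\ell=2^{i/n!}$ with $1\le i\le N_n$, where $n$ is now the index in the definition of $\Lim$. The left-hand side telescopes, and for large $n$ its average is at most $m\,n!\,S(L_n)/N_n$. This converges to $\ln\lambda\cdot\liminf_LS(L)/\ln L$. On the right-hand side, concavity lets us move $\Lim\mathbb E$ inside the conditional entropies. The two averaged states of $ab$ converge to the state in $\Psi_2$ as $\delta\to0$. By continuity in finite dimension and \eqref{eq:target},
\[
\ln\lambda\cdot\liminf_{L\to\infty}\frac{S(L)}{\ln L}\ge2p\big(\tfrac16-\epsilon\big)\ln\lambda-2\ln2 .
\]
It remains to let $\lambda\to\infty$ and then $\epsilon\to0$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:modes}}\label{app:modes}

The two chiralities are independent tensor factors of $\cF$ and are mirror images of each other. We treat $k>0$. For complex $g=g_1+ig_2$ we put $\zeta_g:=1_{k>0}\hat g$ and
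\[
\Phi(g):=\phi(\zeta_{g_1})+i\phi(\zeta_{g_2})=a^*(\zeta_g)+a(\zeta_{\bar g}).
\]
Then $[\Phi(g)^*,\Phi(h)]=-i\int\bar gh'$.

For complex $G\in C_c^\infty(\R)$ let $G^\pm(x):=G(\ln|x|)1_{\pm x>0}$. For $k>0$ we have
\[
k\,\widehat{G^\pm}(k)=\frac{\mp i}{2\pi}\int\hat G(\theta)\,\Gamma(1+i\theta)e^{\pm\pi\theta/2}k^{-i\theta}d\theta .
\]
Plancherel's theorem in the variable $\ln k$ and $|\Gamma(1+i\theta)|^2=\pi\theta/\sinh\pi\theta$ give
\begin{equation}\label{eq:mellin}
\la\zeta_{G^\pm},\zeta_{F^\pm}\ra=\int\frac{\theta e^{\pm\pi\theta}}{2\sinh\pi\theta}\,\overline{\hat G}\hat F\,\frac{d\theta}{2\pi},\qquad
\la\zeta_{G^+},\zeta_{F^-}\ra=-\int\frac{\theta}{2\sinh\pi\theta}\,\overline{\hat G}\hat F\,\frac{d\theta}{2\pi}.
\end{equation}

Fix a small $\delta>0$ and a real $\beta\in C_c^\infty(0,1+\delta)$ with $\sum_{n\in\Z}\beta(s+n)^2=1$. Write $\ln\lambda=(1+\delta)R$. For the integers $m$ with $\theta_m:=2\pi m/R\in[\delta,1/\delta]$ we set
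\[
G_m(s):=(\theta_mR)^{-1/2}e^{i\theta_ms}\beta(s/R),\qquad a_m:=\Phi(G_m^-),\qquad b_m:=\Phi(G_m^+)^* .
\]
The periodisation of $\beta^2$ is constant. Hence $-i\int\overline{G_m}G_{m'}'=\delta_{mm'}$ and $\int G_mG_{m'}'=0$ exactly. So the $a_m$ and $b_m$ are annihilation operators of mutually independent canonical modes. They generate type I factors in $\cR(-\lambda,-1)$ and $\cR(1,\lambda)$, respectively.

As $R\to\infty$, the function $\hat G_m$ concentrates at $\theta_m$. With $\bar n_m:=(e^{2\pi\theta_m}-1)^{-1}$, formula \eqref{eq:mellin} gives, uniformly in $m$,
\[
\la a_m^*a_m\ra=\bar n_m+o(1),\qquad\la b_m^*b_m\ra=\bar n_m+o(1),\qquad\la b_ma_m\ra=-\sqrt{\bar n_m(\bar n_m+1)}+o(1),
\]
while $\la a_m^2\ra$, $\la b_m^2\ra$ and $\la b_m^*a_m\ra$ tend to zero. Gaussian states of two modes depend continuously in trace norm on their covariance. So the state of the pair $(a_m,b_m)$ approaches the pure state with vector proportional to $\sum_r(-e^{-\pi\theta_m})^r|r\ra|r\ra$. Its entanglement entropy is $s_{\mathrm B}(2\pi\theta_m)$, where
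\[
s_{\mathrm B}(y):=\frac y{e^y-1}-\ln(1-e^{-y}),\qquad\int_0^\infty s_{\mathrm B}(y)\,dy=\frac{\pi^2}3 .
\]

Give each mode its own auxiliary space $\C^{d'}$. With the matrix units $e_{rr'}$ of the mode in the number basis, apply the unitary
\[
\sum_{r,r'<d'}e_{rr'}\otimes|r'\ra\la r|+\sum_{r\ge d'}e_{rr}\otimes1 .
\]
For the limiting pure state, the two auxiliary systems end up in a mixture of the truncated state and $|0\ra|0\ra$. The weight of the latter is $e^{-2\pi\theta_md'}$. Choose first $d'$ large, depending only on $\delta$, and then $R$ large. Then each auxiliary pair has conditional entropy at most $-s_{\mathrm B}(2\pi\theta_m)+\delta^2$.

Let $\su_a$ and $\su_b$ be the products of these commuting unitaries over the left and the right modes of both chiralities. Subadditivity of the conditional entropy gives
\[
-S(a|b)\ge2\sum_m\big(s_{\mathrm B}(2\pi\theta_m)-\delta^2\big)\ge\frac R\pi\int_\delta^{1/\delta}s_{\mathrm B}(2\pi\theta)\,d\theta-\frac{\delta R}\pi-o(R).
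\]
As $\delta\to0$, the coefficient of $R$ tends to $\frac1\pi\cdot\frac1{2\pi}\cdot\frac{\pi^2}3=\frac16$. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:var}]
By Theorem~\ref{thm:main}, it suffices to show that $D=0$ forces a variance $o(\ln L)$. In Lemma~\ref{lem:drude} choose $f$ with $\hat f\neq0$ on $[-1,1]$. Split $\rho_\ell(f)\Omega$ at the energies $1/(M\ell)$ and $M/\ell$. Using \eqref{eq:comp} for the lowest part and \eqref{eq:fsum} for the highest, we get
\[
\|\rho_\ell(f)\Omega\|^2\le C/M+M\,m_\ell([0,M/\ell])+o(1).
\]
If $\sigma(\{0\})=0$, the middle term tends to zero for every $M$. Hence $\sfs(\{|k|\le1/\ell\})=o(\ell^{-2})$. The variance is at most $C\int\min(L^2,k^{-2})\,d\sfs=o(\ln L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
Under the Jordan--Wigner transformation, $\omega^g$ becomes a translation-invariant state of a finite-range spin chain, with the same entropies of intervals. It has minimal energy density and is therefore a ground state \cite[Sect.~6.2.7]{BR97}.

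We use two results of Benfatto and Mastropietro for small $|g|$ \cite[Eqs.~(6)--(9) and Thm.~1.1]{BM10}. First, the truncated imaginary-time density correlation tends to zero at large space-time distances. Second, its Fourier transform at frequency $y$ and wave number $k$ has, near the origin, the form
\begin{equation}\label{eq:BM}
\hat G(y,k)=\frac K{\pi v}\,\frac{v^2k^2}{y^2+v^2k^2}+r(y,k).
\end{equation}
Here $r$ is continuous with $r(0,0)=0$, and $K=1+O(g)$, $v=\sqrt{1-\mu^2}+O(g)$.

The first result shows that $\sfs$ does not charge $\{\eps=0\}$. For $y\neq0$, the finite-volume version of $\hat G$ is the Laplace transform of a real-time commutator. The Lieb--Robinson bound allows us to pass to the limit, cf.\ \cite{MP18}, and we obtain
\[
\hat G(y,k)\,\frac{dk}{2\pi}=\int_\eps\frac{2\eps}{\eps^2+y^2}\,\sfs(dk,d\eps).
\]
Letting $y\downarrow0$ and using \eqref{eq:BM} proves \eqref{eq:comp}.

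For fixed $y,M>0$ and large $\ell$, the same identity and \eqref{eq:BM} give
\[
\int\frac{y^2\,m_\ell(d\eps)}{y^2+\eps^2}\ge\int\frac{(M/\ell)^2\,m_\ell(d\eps)}{(M/\ell)^2+\eps^2}=\frac{Kv}\pi\int\frac{M^2k^2|\hat f(k)|^2}{M^2+v^2k^2}\,\frac{dk}{2\pi}+o(1).
\]
Letting $\ell\to\infty$, $M\to\infty$ and $y\to0$, we find $D\ge Kv/\pi>0$. So Theorem~\ref{thm:main} applies, with $p_g:=p$.

For this model $z(0)=\frac12(a_0^*a_1+a_1^*a_0)$. As $g\to0$, translation-invariant ground states accumulate only at those of the free chain, in which $z(0)$ has expectation $\sqrt{1-\mu^2}/\pi$. Hence $\|\overline{z(0)}\|\le\sqrt{1-\mu^2}/\pi+o(1)$. The inequality $Kv/\pi\le D\le p_g\|\overline{z(0)}\|$ then shows that $p_g\to1$.

Finally, condition $\omega^g$ on the projection $1_{\hat D>0}$, which commutes with $H$ and $P$. The result is a translation-invariant ground state whose structure factor is at most $\sfs/p_g$. It has finite compressibility and $p=1$, so it satisfies \eqref{eq:main}.
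\end{proof}

\end{document}
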